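\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{itemsep=0.5ex,leftmargin=2.5em,label={\rm(\roman*)}}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Lf}{\mathcal{L}^{\mathrm{f}}}
\newcommand{\LM}{\mathcal{L}^{\mathcal{M}}}
\newcommand{\CM}{\operatorname{Cor}^{\mathcal{M}}}
\newcommand{\db}{\overline{\delta}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
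\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\CoLie}{\operatorname{Lie}^c}

\title{Goncharov's conjecture in weight four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Goncharov's polylogarithmic complex of weight four computes motivic cohomology in all positive degrees, for every field of characteristic zero whose algebraic closure satisfies Beilinson--Soul\'e vanishing in weights two and three. This is unconditional for a number field $F$ and for $F(t)$. In arbitrary weight, we show that Beilinson--Soul\'e vanishing and the Depth Conjecture for formal multiple polylogarithms imply Goncharov's description of $K$-theory, the $K(\pi,1)$-conjecture, and the coincidence of the formal and motivic Lie coalgebras.
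\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Polylogarithms and the $K$-theory of fields}
The classical polylogarithm of weight $n$ is the analytic continuation of the series
\[
\Li_n(x)=\sum_{k\geq 1}\frac{x^k}{k^n},\qquad |x|<1.
\]
Goncharov \cite{Gon95} used its functional equations to define the higher Bloch groups. Throughout, fields have characteristic zero and all groups, including $F^\times$ and $K_i(F)$, are tensored with $\Q$. For $n\geq2$ the space $\B_n(F)$ is spanned by symbols $\{x\}_n$, $x\in\mathbb{P}^1(F)$. The relations are $\{0\}_n=\{\infty\}_n=0$ and $\eta(0)=\eta(1)$, for every combination $\eta$ of elements of $F(t)$ annihilated by the map $x\mapsto\{x\}_{n-1}\otimes x$ (by $x\mapsto(1-x)\wedge x$ if $n=2$). These spaces form a complex in degrees $1,\dots,n$,
\[
\Gamma(F,n)\colon\quad \B_n(F)\lra\B_{n-1}(F)\otimes F^\times\lra\cdots\lra\B_2(F)\otimes\Lambda^{n-2}F^\times\lra\Lambda^nF^\times,
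\]
and Goncharov conjectured that
\begin{equation}\label{eq:conj}
H^i\Gamma(F,n)\cong H^i(F,\Q(n))=\gr^n_\gamma K_{2n-i}(F).
\end{equation}
For $i\leq0$ this says that $H^i(F,\Q(n))=0$, which is \emph{Beilinson--Soul\'e vanishing in weight $n$}.

Charlton, Matveiakin, Radchenko and Rudenko \cite{CMRR} extended the construction to multiple polylogarithms. They start from a Lie coalgebra $\A(F)$ whose weight $n$ part is spanned by tuples $(x_0,\dots,x_n)\in F^{n+1}$, modulo a few elementary relations. Its cobracket is
\begin{equation}\label{eq:cobracket}
\delta(x_0,\dots,x_n)=\sum_{j=0}^n\sum_{i=1}^{n-1}(x_j,\dots,x_{j+i})\wedge(x_j,x_{j+i+1},\dots,x_{j+n}),
\end{equation}
with indices modulo $n+1$. They put $\Lf(F)=\A(F)/\RR(F)$, where $\RR_1=0$, and $\RR_n(F)$ consists of the differences of specializations $\Sp_{t\to0}\eta-\Sp_{t\to1}\eta$ of elements $\eta\in\A_n(F(t))$ with $\delta\eta=0$ in $\Lambda^2\Lf(F(t))$. We write $\Li_n(x)=-(1,0,\dots,0,x)\in\A_n(F)$. They conjecture that $\Lf(F)$ is the Lie coalgebra of mixed Tate motives, and that its cohomology is the right-hand side of \eqref{eq:conj}. They also expect the map $\B_n(F)\to\Lf_n(F)$, $\{x\}_n\mapsto\Li_n(x)$, to be injective, and leave this open \cite[\S4.3]{CMRR}.

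One conjecture in this circle involves neither motives nor $K$-theory. For a graded Lie coalgebra $\mathcal{L}$, let $\overline{\mathcal{L}}=\mathcal{L}/\mathcal{L}_1$, with the truncated cobracket $\db$. By the \emph{Depth Conjecture in weight $n$} we mean the exactness of
\begin{equation}\label{eq:depth}
\B_n(F)\lra\Lf_n(F)\xrightarrow{\ \db\ }\bigl(\Lambda^2\overline{\Lf}(F)\bigr)_n\lra\bigl(\Lambda^3\overline{\Lf}(F)\bigr)_n\lra\cdots.
\end{equation}
This follows from the version in \cite[\S4.3]{CMRR}, according to which the depth-graded Lie coalgebra of $\overline{\Lf}(F)$ is cofree on the classical polylogarithms.

Conjecture \eqref{eq:conj} is known for $i=n$, and for $n=2$, $i=1$ by Suslin \cite{Sus90}. The degree $i=n-1$ was treated by Bolbachan \cite{Bol}. Kupers, Rudenko and Sierra \cite{KRS1} proved a version in weight three, with the group defined by the $22$-term relation in place of $\B_3$, up to an error term coming from $H^0(F,\Q(2))$. They also presented the motivic Lie coalgebra of a number field by multiple polylogarithms \cite{KRS2}. In weight four, Goncharov and Rudenko \cite{GR} constructed maps $K_{8-i}(F)\to H^i\Gamma(F,4)$ and deduced Zagier's conjecture on $\zeta_F(4)$. To our knowledge, $H^1\Gamma(F,4)$ has not been determined even for number fields.

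\begin{theorem}\label{thm:four}
Let $F$ be a field of characteristic zero.
\begin{enumerate}
\item The map $\B_3(F)\to\Lf_3(F)$ is an isomorphism, and there is an exact sequence
\[
0\lra\B_4(F)\lra\Lf_4(F)\lra\Lambda^2\B_2(F)\lra0.
\]
\item Suppose that $\overline{F}$ satisfies Beilinson--Soul\'e vanishing in weights $2$ and $3$. Let $E=F$ or $E=F(t)$. Then for $2\leq n\leq4$ and $i\geq1$ we have
\[
H^i\Gamma(E,n)\cong H^i(\Lf(E),\Q)_n\cong\gr_\gamma^nK_{2n-i}(E).
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:number}
Let $F$ be a number field. Then \eqref{eq:conj} holds in weight four for $F$ and for $F(t)$. In particular,
\[
K_7(F)\cong\ker\bigl(\B_4(F)\lra\B_3(F)\otimes F^\times\bigr).
\]
An element of this kernel on which the single-valued tetralogarithm vanishes for all complex embeddings is zero; that is, it is a specialization of functional equations.
\end{corollary}

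The method is not tied to weight four.

\begin{theorem}\label{thm:all}
Let $n\geq2$. Suppose that all fields of characteristic zero satisfy Beilinson--Soul\'e vanishing in weights less than $n$ and the Depth Conjecture in weights at most $n$. Then the following holds for every such field $F$.
\begin{enumerate}
\item The $K(\pi,1)$-conjecture holds in weights at most $n$: the minimal model of the motivic cochain algebra of $F$ has no generators of degree greater than one in these weights.
\item The space $\Lf_n(F)$ is the weight $n$ part of the motivic Lie coalgebra of $F$.
\item The map $\B_n(F)\to\Lf_n(F)$ is injective.
\item For $i\geq1$ we have $H^i\Gamma(F,n)\cong H^i(\Lf(F),\Q)_n\cong\gr_\gamma^nK_{2n-i}(F)$.
\end{enumerate}
\end{theorem}

We prove no new case of Beilinson--Soul\'e vanishing or of the Depth Conjecture. Thus Theorem~\ref{thm:all} is a reduction, and \eqref{eq:conj} remains open for $n\geq5$.

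\subsection{Outline of the paper}
In \S\ref{sec:motivic} we recall the motivic Lie coalgebra $\LM$, which can be defined without any conjecture, and the realization $r\colon\A\to\LM$. We then have two tasks.

The first is to show that $r$ is surjective. In \S\ref{sec:rank} we prove that motivic classes which are closed modulo weight one are multiple polylogarithms. By a theorem of Galatius, Kupers and Randal-Williams \cite{GKRW}, such a class of weight $n$ comes from vector spaces of dimension at most $n$. It dies once a generic line in each of them is chosen, and the generic lines form the complement of a hyperplane arrangement. Trivializing a top Chern class by linear sections is the idea behind Grassmannian polylogarithms \cite{BMS,Gon95}, and the rank filtration was related to multiple polylogarithms in \cite{KRS1,KRS2}.

The second is to show that motivic relations come from functional equations. In \S\ref{sec:relations} we do this with the semilocal simplex used by Suslin \cite{Sus03} and Levine \cite{Lev08}. In \S\ref{sec:low} we transfer the known depth reductions in weight at most four to $\LM$. The theorems are proved in \S\ref{sec:proofs}.

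\section{The motivic Lie coalgebra}\label{sec:motivic}
We work in the derived $\infty$-category of $\Q$-vector spaces, and all tensor products of algebras are derived.

\subsection{Minimal models}
For a connected regular affine $\Q$-scheme $X$ put
\[
\N(X)=\bigoplus_{n\geq0}\N_n(X),\qquad\N_n(X)=R\Gamma(X,\Q(n)).
\]
This is a commutative algebra graded by weight, with $\N_0=\Q$. It commutes with filtered colimits of rings. The Chern character is a natural equivalence of commutative algebras \cite[\S14]{CD}
\begin{equation}\label{eq:ch}
K(X)\simeq\bigoplus_{n\geq0}\N_n(X)[2n].
\end{equation}
Let $Q$ denote the derived indecomposables of an augmented commutative algebra, and put
\[
\LL(X)=Q(\N(X))[1],\qquad\LM(X)=H^0\LL(X),\qquad\Theta(X)=\N(X)\otimes_{\Sym\N_1(X)}\Q .
\]

Concretely, $\N(X)$ has a minimal model $(\Sym V,d)$ with $V=\bigoplus_{n\geq1}V_n$ and decomposable differential. The generators of weight $n$ and degree $i+1$ form the space $V_n^{i+1}=H^i\LL_n(X)$. The component $V^1\to\Lambda^2V^1$ of $d$ is the cobracket of $\LM(X)$. For a field, in the range of weights where $V^{>1}=0$, this is the Lie coalgebra of Bloch and K\v{r}\'{\i}\v{z} \cite{BK}. The minimal model of $\Theta(X)$ is $\Sym V_{\geq2}$. For $n\geq2$, taking the linear part of a cocycle gives natural maps
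\begin{equation}\label{eq:linear}
H^{i+1}\Theta_n(X)\lra H^i\LL_n(X).
\end{equation}

\begin{lemma}\label{lem:model}
Suppose that for $m<n$ we have $H^{>0}\LL_m(X)=0$ and $X$ satisfies Beilinson--Soul\'e vanishing in weight $m$. Then $V_m=V^1_m$ for $m<n$, and $H^1(X,\Q(n))$ is the kernel of $\delta$ on $\LM_n(X)$. If also $H^{>0}\LL_n(X)=0$, then $H^i(X,\Q(n))=H^i(\LM(X),\Q)_n$ for $i\geq1$.
\end{lemma}
\begin{proof}
If the generators of weight less than $m$ have degree one, then the decomposable elements of weight $m$ have degree at least two. So $V_m^i=H^i(X,\Q(m))$ for $i\leq0$. The first claim follows by induction, and the others are read off from the minimal model.
\end{proof}

\subsection{Complements of hyperplanes}
Call an $F$-variety \emph{linearly fibred} if it is obtained from $\Spec F$ by repeatedly replacing $Y$ with the complement of finitely many disjoint sections in $Y\times\mathbb{A}^1$. The configuration spaces $\Conf_s$ of the line and products of moduli spaces $M_{0,s}$ are examples. The complement of any arrangement of affine hyperplanes becomes linearly fibred after more hyperplanes are removed: project along a line, and apply induction to the images of the vertical hyperplanes and of the pairwise intersections of the others.

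\begin{lemma}\label{lem:fibred}
If $U$ is linearly fibred, then $H^i\LL(F)\to H^i\LL(U)$ is bijective for $i\neq0$ and injective for $i=0$. For $U=\mathbb{A}^1\setminus S$ with $S\subset F$, the quotient $\LM(U)/\LM(F)$ is the cofree Lie coalgebra $\CoLie(\Q^S)$ on the units $t-s$, $s\in S$.
\end{lemma}
\begin{proof}
Let $Y'\subset Y\times\mathbb{A}^1$ be the complement of a set $S$ of disjoint sections. By localization, $\N(Y')$ is a free $\N(Y)$-module on $1$ and the units $t-s$. Hence $\N(Y')\otimes_{\N(Y)}\Q$ is the trivial algebra $\Q\oplus\Q^S[-1]$, with $\Q^S$ in weight one. The cone of $\LL(Y)\to\LL(Y')$ is therefore $\CoLie(\Q^S)$, in degree zero. So the cone of $\LL(F)\to\LL(U)$ lies in degree zero, and a rational point of $U$ splits this map.
\end{proof}

\subsection{Motivic realization}
Call a tuple of elements of a ring \emph{admissible} if each difference of two entries is zero or a unit. The next proposition is Goncharov's construction \cite{Gon19}, in families.

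\begin{proposition}\label{prop:real}
To admissible tuples one can assign elements $\CM(x_0,\dots,x_n)\in\LM_n(R)$, natural in $R$ and satisfying \eqref{eq:cobracket} and the shuffle relations, with the following properties.
\begin{enumerate}
\item For a field they define a morphism of Lie coalgebras $r\colon\A(F)\to\LM(F)$, bijective in weight one. It annihilates $\RR(\Q)$.
\item For $n\geq2$ and $a\in F$ there is a retraction $\Sp_{t\to a}\colon\LM_n(F(t))\to\LM_n(F)$ with $\Sp_{t\to a}\circ\, r=r\circ\Sp_{t\to a}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $U$ be linearly fibred over $\Q$. By Borel's theorem \cite{Bor} and Lemma~\ref{lem:fibred}, $\LL(U)$ lies in degree zero, and $\LM(U)$ is the Lie coalgebra of mixed Tate motives over $U$ \cite{Lev10}. Consider its realization in framed admissible Hodge--Tate variations on $U(\mathbb{C})$. This is injective on the constants $\LM(\Q)$ \cite{DG}. It is bijective modulo constants, both quotients being dual to the graded Malcev Lie algebra of $U(\mathbb{C})$ \cite{HZ,Lev10}. So it is injective, and its image consists of the elements whose fibre at a rational point is motivic.

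In particular, the Hodge correlators on $\Conf_s$ lift uniquely to $\LM(\Conf_s)$. We define $\CM$ by pulling back these lifts. The defining relations of $\A$, the shuffle relations and \eqref{eq:cobracket} are identities on linearly fibred varieties, so they follow from their Hodge versions \cite[\S5.1]{CMRR}. The vanishing of $r$ on $\RR(\Q)$ is proved in \cite[\S5.2]{CMRR}.

For (ii), let $t_1\cdots t_b=0$ be a normal crossing divisor on a regular scheme $Y$, with complement $j\colon Y^\circ\to Y$, and let $\iota\colon Z\to Y$ be the stratum $t_1=\dots=t_b=0$. By purity, the algebra $\bigoplus_nR\Gamma(Z,\iota^*j_*\Q(n))$ is free over $\N(Z)$ on the weight one classes $t_1,\dots,t_b$. It receives a map from $\N(Y^\circ)$. For $n\geq2$ we obtain a map $\Sp\colon\LM_n(Y^\circ)\to\LM_n(Z)$, natural in $(Y,Y^\circ,Z)$. The local ring of $\mathbb{A}^1_F$ at $a$ gives $\Sp_{t\to a}$.

A tuple in $F(t)$ with $s\geq2$ distinct entries maps the spectrum of this local ring to $\overline{M}_{0,s+1}$. By naturality, it suffices to compute the specialization of the universal correlator to an open stratum of $\overline{M}_{0,s+1}$. The strata are linearly fibred, so we may use the Hodge realization, which commutes with $\iota^*j_*$ \cite{Tub}. There the required formula is Malkin's theorem \cite[Theorem 28]{Mal}; see \cite[\S5.1]{CMRR}.
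\end{proof}

We denote the image of $r$ by $\PP(F)$, and the span of the elements $r(\Li_n(x))$ by $\D_n(F)$.

\begin{lemma}\label{lem:line}
Let $U=\mathbb{A}^1\setminus S$ with $S\subset F$. The class of $\CM(t,s_1,\dots,s_n)$ in $\CoLie(\Q^S)$ is the word $s_1\cdots s_n$. Consequently $\alpha(x)-\alpha(y)\in\PP_n(F)$ for all $\alpha\in\LM_n(U)$ and $x,y\in U(F)$.
\end{lemma}
\begin{proof}
The terms of \eqref{eq:cobracket} with no constant factor are those with $x_j=t$, and they give the deconcatenation of words. This proves the first claim. By Lemma~\ref{lem:fibred}, these correlators and the constants span $\LM_n(U)$.
\end{proof}

\section{Classes which are closed modulo weight one}\label{sec:rank}
This section is devoted to the following statement, which uses no conjecture.

\begin{proposition}\label{prop:key}
For every field $F$ and $n\geq2$, the map $H^{i+1}\Theta_n(F)\to H^i\LL_n(F)$ vanishes for $i>0$ and takes values in $\PP_n(F)$ for $i=0$.
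\end{proposition}

\subsection{The rank filtration}
Let $\mathcal{C}$ be the category of spectra of localizations of polynomial rings over $F$. Fix an odd integer $j$ much larger than $n$. For $X\in\mathcal{C}$, let $\mathbf{B}(X)$ be Segal's $j$-fold delooping of the groupoid of free $\mathcal{O}(X)$-modules of finite rank. It is a simplicial groupoid. Its $p$-simplices are families of modules $(W_a)$ indexed by the $p$-simplices of $S^j$ other than the base point. The simplicial operators form direct sums and discard the summands sent to the base point. There is a natural map $\widetilde{C}_*(\mathbf{B}(X))[-j]\to K(X)$, which for $X=\Spec F$ is an isomorphism on homology in degrees less than $j$.

Filter $\mathbf{B}$ by the rank of $W=\bigoplus W_a$. In the stable range, the homology in degree $d+j$ of the $m$-th graded piece of $\mathbf{B}(F)$ is the $E_\infty$-homology of $\coprod_m\mathrm{BGL}_m(F)$ in rank $m$ and degree $d$. By \cite{GKRW},
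\begin{equation}\label{eq:gkrw}
H^{E_\infty}_{m,d}=0\qquad\text{for }d<2m-2.
\end{equation}

The group $\mathrm{B}\mathcal{O}(X)^\times$ acts on $\mathbf{B}(X)$ by tensor product, preserving the rank. Let $\mathbf{P}(X)$ be the pointed homotopy quotient of the part of rank at most $n$. Explicitly, one divides the automorphism group of each nonzero family by the scalars. The action on $K(X)$ is through the algebra
\[
\Lambda(X)=C_*(\mathrm{B}\mathcal{O}(X)^\times)\simeq\Sym\bigl(\mathcal{O}(X)^\times[1]\bigr).
\]
Since $\operatorname{Pic}X=0$, the map $Q\Lambda(X)\to QK(X)\to\LL_1(X)[1]$ is an equivalence. So we have natural maps
\[
\widetilde{C}_*(\mathbf{P}(X))[-j]\lra K(X)\otimes_{\Lambda(X)}\Q\lra Q\bigl(K(X)\otimes_{\Lambda(X)}\Q\bigr)\simeq\bigoplus_{m\geq2}\LL_m(X)[2m-1].
\]
For a presheaf of spaces $\mathbf{Y}$ on $\mathcal{C}$ write $\LL_n(\mathbf{Y})=\operatorname{RHom}(C_*(\mathbf{Y}),\LL_n)$. The component $m=n$ above is a cohomology class $u$ of $\LL_n(\mathbf{P})$.

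Now take $X=\Spec F$. A map from the free algebra $\Lambda(F)$ is determined up to homotopy by its effect on $F^\times$, so $K(F)\otimes_{\Lambda(F)}\Q\simeq\bigoplus_m\Theta_m(F)[2m]$. By \eqref{eq:gkrw}, ranks greater than $n$ contribute only to degrees $d\geq2n$, and this persists in the homotopy quotient. Hence every class in $H^{i+1}\Theta_n(F)$ with $i\geq0$, which has homotopical degree $d=2n-1-i$, lifts to $\widetilde H_{d+j}(\mathbf{P}(F))$. Its image under \eqref{eq:linear} is the value of $u$ on the lift. Put
\[
\Psi=\operatorname{cone}\bigl(\PP_n(F)\lra\tau^{\geq0}\LL_n(F)\bigr).
\]
To prove Proposition~\ref{prop:key}, it suffices to show that $u$ has zero image in $H^*(\mathbf{P}(F);\Psi)$.

\subsection{Choosing a generic line}
Let $\mathbf{B}'(X)$ be the simplicial groupoid of families of pairs $(W_a,w_a)$ of total rank at most $n$, where the vector $w_a\in W_a$ is part of a basis if $W_a\neq0$. In a direct sum the vectors are added. Forgetting them gives a map $\mathbf{B}'\to\mathbf{P}$.

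\begin{lemma}\label{lem:vector}
The pullback of $u$ to $\mathbf{B}'$ vanishes.
\end{lemma}
\begin{proof}
In each simplicial degree, $\mathbf{B}'$ is a disjoint union of presheaves $X\mapsto\mathrm{B}(H(X))$, where $H$ is a product of groups $\GL_b\ltimes\mathbb{A}^b$ with $b<n$. The algebra $\N(X\times\GL_b)$ is free over $\N(X)$ on generators of weights $1,\dots,b$. Thus $\LL_n(H^q)\simeq\LL_n(F)$ for all $q$, and $\LL_n(\mathrm{B}H)\simeq\LL_n(F)$.

It follows that $\LL_n(\mathbf{B}')$ is the cochain complex, with coefficients in $\LL_n(F)$, of the simplicial set of components of $\mathbf{B}'$. This simplicial set is the $n$-th symmetric product of $S^j$. As $j$ is odd, the inclusion of $S^j$ into it is a rational equivalence. So it is enough to restrict $u$ to the part of $\mathbf{B}'$ of rank at most one. This part is $S^j$ and represents $1\in K_0$, which vanishes in the indecomposables.
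\end{proof}

For an $F$-vector space $W\neq0$, let $U(W)\in\mathcal{C}$ be the complement of all $F$-rational hyperplanes in the space of lines of $W$. Put $U(0)=\Spec F$. A linear surjection $W\to W'$, given up to a scalar, induces a map $U(W)\to U(W')$.

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $\mathcal{J}$ be the Grothendieck construction of the simplicial groupoid $\mathbf{P}(F)$. Its nerve is equivalent to $\mathbf{P}(F)$, and $(W_a)\mapsto U(\bigoplus W_a)$ is a functor $U\colon\mathcal{J}\to\mathcal{C}$. Let $\mathbf{U}$ be its homotopy colimit in presheaves.

An object of $\mathbf{U}(X)$ is a family $(W_a)$ of $F$-vector spaces with a vector $w\in W\otimes\mathcal{O}(X)$ on which every nonzero element of $W^*$ takes a unit value. A morphism is a map $\lambda\cdot(g_a)$ that respects the vectors, where $\lambda\in\mathcal{O}(X)^\times$ and the $g_a$ are $F$-linear isomorphisms. The component of $w$ in a nonzero $W_a\otimes\mathcal{O}(X)$ is part of a basis. So there is a map $\mathbf{U}\to\mathbf{B}'$, and the two compositions
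\[
\mathbf{U}\lra\mathbf{B}'\lra\mathbf{P},\qquad\mathbf{U}\lra\mathbf{P}(F)\lra\mathbf{P}
\]
agree, where $\mathbf{P}(F)$ is viewed as a constant presheaf. By Lemma~\ref{lem:vector}, the restriction of $u$ to $\mathbf{P}(F)$ becomes zero in $\LL_n(\mathbf{U})=\operatorname{holim}_{\mathcal{J}}\LL_n(U(W))$.

An element $\alpha\in\LM_n(U(W))$ is defined on the complement of finitely many hyperplanes. Its values at the rational points of this complement all agree modulo $\PP_n(F)$, by Lemma~\ref{lem:line} applied to the line through two of them. This defines a map $\LM_n(U(W))\to\LM_n(F)/\PP_n(F)$, natural in $W$. Let $N(W)$ be its kernel. By Lemma~\ref{lem:fibred}, the natural map
\[
\Psi\lra\operatorname{cone}\bigl(N(W)\lra\tau^{\geq0}\LL_n(U(W))\bigr)
\]
is an equivalence. Therefore the map of constant diagrams $\LL_n(F)\to\Psi$ on $\mathcal{J}$ factors through the diagram $\LL_n(U(W))$. Hence $u$ vanishes in $H^*(\mathbf{P}(F);\Psi)$.
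\end{proof}

\section{Motivic relations and functional equations}\label{sec:relations}
\subsection{The semilocal simplex}
Let $\Omega=F(u_1,u_2,\dots)$ be a rational function field in infinitely many variables. Let $R_p$ be the semilocal ring of the algebraic simplex $\Delta^p_\Omega$ at its vertices. These rings form a simplicial ring with $R_0=\Omega$, and $R_1\subset\Omega(t)$ consists of the functions regular at $0$ and $1$.

Part (i) of the next lemma is a form of the rational contractibility in \cite{Sus03,Lev08}. Part (ii) is a variant of the theorem of Bhatt and Lurie that $K$-theory is left Kan extended from smooth algebras \cite[Appendix A]{EHKSY}.

\begin{lemma}\label{lem:simplex}
Let $\mathcal{F}$ be $\LL_n$ or $\Theta_n$, with $n\geq1$.
\begin{enumerate}
\item The total complex of $\mathcal{F}(R_\bullet)$ is acyclic.
\item We have $\mathcal{F}(R_p)\simeq\hocolim_L\mathcal{F}(L)$, where $L$ runs over the poset of finitely generated subfields of $R_p$.
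\end{enumerate}
\end{lemma}
\begin{proof}
For a connected regular semilocal ring $R$ we have $K_0(R)=\Q$. By \eqref{eq:ch} and the Milnor--Moore theorem, $\N_m(R)[2m]$ is then a natural retract of $\widetilde C_*(\mathrm{BGL}(R))$ for $m\geq1$. The Harrison and bar complexes give $\mathcal{F}$ a finite filtration whose graded pieces are retracts of sums of shifted tensor products of such $\N_m$. Both claims pass to cones, retracts and filtered colimits. So we may take $\mathcal{F}(R)=\widetilde C_*(\mathrm{B}G(R))$, where $G$ is a product of general linear groups.

(i) The simplicial ring $R_\bullet$ has $\pi_0=0$, so it is a contractible Kan complex. For $p\geq1$, the boundary of a $p$-simplex in $G(R_\bullet)$ can thus be filled by matrices over $R_p$. These are invertible at the vertices, hence invertible. So $G(R_\bullet)$ is contractible.

(ii) The poset has the least element $\Q$, so we may use unreduced chains. Call $(g_0,\dots,g_q)\in G(R)^{q+1}$ \emph{generic} if $(g_0^{-1}g_1,\dots,g_0^{-1}g_q)$ comes from a homomorphism $\Q(G^q)\to R$ defined on the function field. The generic tuples span a subcomplex $C_*^{\rm gen}(R)$ of the bar complex, with
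\[
C_q^{\rm gen}(R)=\Q\bigl[\operatorname{Hom}(\Q(G^q),R)\bigr].
\]
The functor $C_q^{\rm gen}$ satisfies (ii), because there is a least subfield containing the image of a given homomorphism.

Let $\mathcal{Z}$ be the quotient of the bar complex by $C_*^{\rm gen}$. Over $R_p$, or over a rational function field in infinitely many variables, finitely many generic tuples stay generic when we prepend an element of $G$ whose entries are new variables. So the generic tuples form a free resolution of $\Q$, and $\mathcal{Z}$ is acyclic on these rings.

It remains to see that $\hocolim_L\mathcal{Z}(L)$ is acyclic. Any homology class comes from the subposet $\mathcal{E}_s$ of fields involving only $u_1,\dots,u_s$ among the variables of $\Omega$, for some $s$. For $L\in\mathcal{E}_s$, the field $L(u_{s+1},\dots,u_{s+b})$ is contained in $R_p$. Hence the map from $\hocolim_{\mathcal{E}_s}\mathcal{Z}(L)$ factors through $\hocolim_{\mathcal{E}_s}\mathcal{Z}(L(u_{s+1},\dots,u_{s+b}))$. The class dies there for large $b$, since the colimit over $b$ is acyclic.
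\end{proof}

\begin{corollary}\label{cor:simplex}
Let $\mathcal{F}$ be $\LL_n$ or $\Theta_n[1]$, and suppose that $H^{>0}\mathcal{F}$ vanishes on all fields. Then it vanishes on each $R_p$, the space $H^0\mathcal{F}(R_p)$ is spanned by classes coming from subfields, and the simplicial vector space $H^0\mathcal{F}(R_\bullet)$ has $\pi_0=\pi_1=0$.
\end{corollary}
\begin{proof}
The first two claims follow from Lemma~\ref{lem:simplex}(ii). By (i), the first quadrant spectral sequence $E^2_{p,q}=\pi_pH^{-q}\mathcal{F}(R_\bullet)$ converges to zero. No differential affects $E^2_{0,0}$ or $E^2_{1,0}$.
\end{proof}

\subsection{Deformation of relations}
Fix $n\geq2$. Let $T(R)$ be the vector space with basis the admissible tuples in $R^{n+1}$. Let $T^{\rm cl}(R)$ be the vector space with basis the symbols $[x]$, where $x$ is a unit and $1-x$ is zero or a unit. Both map naturally to $\LM_n(R)$, through $\CM$ and $\Li_n$. We denote these maps by $r$ as well.

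We call the following elements \emph{standard relations}. In $T(\Q)$ they are the constant tuples and
\begin{equation}\label{eq:dist}
(x_0^2,\dots,x_n^2)-\sum_{\pm}(x_0,\pm x_1,\dots,\pm x_n),\qquad x_i>0.
\end{equation}
In $T^{\rm cl}(\Q)$ they are $[x^2]-2^{n-1}([x]+[-x])$ for $x=1,2$. By the distribution relations they vanish in $\Lf_n(\Q)$ and $\B_n(\Q)$, respectively; see \cite[\S2.4]{CMRR} and \cite{Gon95}. So they are annihilated by $r$.

\begin{proposition}\label{prop:deform}
Let $T'$ be $T$ or $T^{\rm cl}$, and suppose that the image of $T'(R_\bullet)$ in $\LM_n(R_\bullet)$ has $\pi_1=0$. Then every $\xi\in T'(F)$ with $r(\xi)=0$ has the form
\[
\xi=\xi_0+\eta(0)-\eta(1),
\]
where $\xi_0$ is a combination of standard relations, $\eta$ is an element of $T'$ of the semilocal ring of $\mathbb{A}^1_F$ at $\{0,1\}$, and $r(\eta)=0$.
\end{proposition}
\begin{proof}
We first check that the standard relations span $\pi_0T'(R_\bullet)$. A tuple defines a partition of its indices according to equal entries. Two tuples over $\Omega$ with the same partition are joined by a straight line, which is admissible over $R_1$. So $\pi_0T(R_\bullet)$ is spanned by partitions. If $x$ has a partition $\sigma$ with $b$ blocks, then \eqref{eq:dist} equals $(1-2^{b-1})\sigma$ plus strictly finer partitions. Together with a constant tuple, these elements span. Similarly, $\pi_0T^{\rm cl}(R_\bullet)$ is spanned by $[1]$ and $[2]$. The standard relations give $(1-2^n)[2]$ and $(1-2^{n-1})[1]-2^{n-1}[2]$.

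Choose $\xi_0$ such that $\xi-\xi_0$ vanishes in $\pi_0T'(R_\bullet)$. Let $N_\bullet\subset T'(R_\bullet)$ be the kernel of $r$. By hypothesis, $\pi_0N_\bullet\to\pi_0T'(R_\bullet)$ is injective. Hence $\xi-\xi_0=\eta(0)-\eta(1)$ with $\eta\in N_1$. The element $\eta$ and the equality $r(\eta)=0$ are defined over some ring $F[u_1,\dots,u_s,t][1/f]$ with $f(u,0)f(u,1)\neq0$. It remains to substitute a general point of $F^s$ for $u$.
\end{proof}

\section{Weights at most four}\label{sec:low}
We do not know in general that $r$ annihilates $\RR(F)$. The depth reductions of Dan \cite{Dan}, Gangl \cite{Gan} and Goncharov--Rudenko \cite{GR} must therefore be checked in $\LM(F)$ itself. For $x,y\neq0$ put $\langle x,y\rangle=\CM(0,0,x,1,y)$. By \eqref{eq:cobracket},
\begin{equation}\label{eq:31}
\db\langle x,y\rangle=\pm\, r(\Li_2(x))\wedge r(\Li_2(y)).
\end{equation}

\begin{lemma}\label{lem:span}
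We have $\PP_2(F)=\D_2(F)$ and $\PP_3(F)=\D_3(F)$. The space $\PP_4(F)$ is spanned by $\D_4(F)$ and the elements $\langle x,y\rangle$.
\end{lemma}
\begin{proof}
Weight two follows from affine invariance. Let $n\in\{3,4\}$, and let $M\subset\PP_n(F)$ be the span of the correlators with a repeated entry. We claim that $M=\PP_n(F)$.

Let $S=\{s_1,\dots,s_n\}$ consist of distinct elements of $F$. Consider the correlators $\CM(t',s'_1,\dots,s'_n)$ on $\mathbb{A}^1\setminus S$, where $t'$ is one of the coordinates $t$ or $1/(t-s_j)$, the $s_l'$ are punctures in this coordinate, and two of them coincide. We compute their classes in $\CoLie_n(\Q^S)$ by Lemma~\ref{lem:line}. For $t'=t$ we get all words with a repeated letter. For $t'=1/(t-s_j)$ we get words in the differences of letters $s_l-s_j$. Take a word $w$ without repetitions, replace $s_j$ by $s_i$, and then subtract $s_j$ from every letter. Modulo words with a repetition, the result is $-w-(ij)w$.

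So in the quotient by all these classes, words are alternating in their letters. The signs of the $(1,2)$-shuffles add up to $1$, and those of the $(2,2)$-shuffles add up to $2$. Hence the quotient is zero. Thus $\CM(t,s_1,\dots,s_n)$ is a constant plus a combination of correlators with a repeated entry. Specializing $t\to s_1$ shows that the constant lies in $M$, and the claim follows.

Translate the repeated entry to $0$. The shuffle relations give
\begin{gather*}
\CM(0,a,0,b)=-2\CM(0,0,a,b),\qquad\CM(0,0,a,0,b)=-3\CM(0,0,0,a,b),\\
\CM(0,a,0,b,c)+\CM(0,c,0,a,b)=-2\CM(0,0,a,b,c).
\end{gather*}
The last relation and its two cyclic rotations can be solved for $\CM(0,a,0,b,c)$. The lemma follows by rescaling.
\end{proof}

\begin{lemma}\label{lem:multi}
Let $\xi\in\A_n(\Q(x_1,\dots,x_s))$ be a combination of tuples whose nonzero differences are products of integer powers of polynomials of degree at most one in each variable. If the Hodge realization of $\xi$ vanishes, then $r(\xi)=0$.
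\end{lemma}
\begin{proof}
Put $L=\Q(x_1,\dots,x_{s-1})$. Then $r(\xi)$ comes from $\LM_n(\mathbb{A}^1_L\setminus S)$ with $S\subset L$. Its class in $\CoLie(\Q^S)$ is determined by the iterated cobracket with all factors of weight one, which vanishes by hypothesis. By Lemma~\ref{lem:fibred}, $r(\xi)$ equals its value at a general point $x_s\in\Q$. By induction we reach $s=0$, where the Hodge realization is injective.
\end{proof}

We use the following results of \cite{GR}; see \S1.2 there. There is a relation $\mathbf{Q}_4$, depending on seven distinct points of $\mathbb{P}^1$, between symbols $\{x,y\}_{3,1}$ and $\{z\}_4$. Each of $x$, $y$, $x/y$ and $z$ is a cross-ratio or a ratio
\[
-\frac{(x_1-x_2)(x_3-x_4)(x_5-x_6)}{(x_2-x_3)(x_4-x_5)(x_6-x_1)}
\]
of six of the points. The relation holds for Hodge correlators, where $\{x,y\}_{3,1}$ is $\pm(0,0,x,1,y)$ plus tetralogarithms of $x$, $y$ and $x/y$. Finally, the space spanned by the symbols over $F$, modulo all $\{z\}_4$, the relation $\mathbf{Q}_4$ and its specializations, is isomorphic to $\Lambda^2\B_2(F)$ via $\{x,y\}_{3,1}\mapsto\{x\}_2\wedge\{y\}_2$. In this quotient a symbol specializes to zero if $x$ or $y$ tends to $0$ or $\infty$.

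\begin{proposition}\label{prop:four}
The formula $\{x\}_2\wedge\{y\}_2\mapsto\langle x,y\rangle$ defines a surjection $\Lambda^2\B_2(F)\to\PP_4(F)/\D_4(F)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:multi}, the generic relation $\mathbf{Q}_4$ holds in $\LM$. By Proposition~\ref{prop:real}(ii), so do its values over any field and their specializations. If $x$ or $y$ tends to $0$ or $\infty$, then $(0,0,x,1,y)$ specializes to a tuple with at most two nonzero entries, whose realization lies in $\D_4(F)$. So the map is well defined. It is surjective by Lemma~\ref{lem:span}.
\end{proof}

\section{Comparison with motivic cohomology}\label{sec:proofs}
\subsection{The induction}
\begin{proposition}\label{prop:main}
Assume that $2\leq n\leq4$, or that the hypotheses of Theorem~\ref{thm:all} hold. Then for every field $F$:
\begin{enumerate}
\item $H^{>0}\LL_n(F)=0$, $H^{>1}\Theta_n(F)=0$ and $\PP_n(F)=\LM_n(F)$;
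\item the kernel of $r\colon\A_n(F)\to\LM_n(F)$ is contained in $\RR_n(F)$;
\item if $\overline F$ satisfies Beilinson--Soul\'e vanishing in weights less than $n$, then $r$ induces isomorphisms $\Lf_n(E)\cong\LM_n(E)$ for $E=F$ and $E=F(t)$;
\item the kernel of $\db$ on $\LM_n(F)$ is $\D_n(F)$;
\item the map $\B_n(F)\to\Lf_n(F)$ is injective.
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on $n$, for all fields at once. In weight one we have $\LL_1(F)=\Lf_1(F)=F^\times$, and vanishing holds. In particular, (iii) applies to every field when $n=2$.

\smallskip
(i) Consider the minimal model $\Sym V_{\geq2}$ of $\Theta(F)$. Its decomposable elements of weight $n$ and degree $q\geq2$ form the space $(\Lambda^q\overline{\PP}(F))_n$. For $n\leq4$ this is because they are products of exactly two generators, each of degree at most one. In the other case it follows from Lemma~\ref{lem:model}. Moreover, the complex
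\begin{equation}\label{eq:free}
\PP_n(F)\lra(\Lambda^2\overline{\PP}(F))_n\lra(\Lambda^3\overline{\PP}(F))_n\lra\cdots
\end{equation}
is exact in degrees $q\geq2$. For $n\leq4$ this follows from \eqref{eq:31}. In the other case it follows from \eqref{eq:depth} and from (iii) in lower weights.

Let $v\in V_n^{i+1}$ with $i\geq0$. Then $dv$ is a cocycle of \eqref{eq:free}, so $dv=dw$ for some $w\in(\Lambda^{i+1}\overline{\PP}(F))_n$. Apply Proposition~\ref{prop:key} to the cocycle $v-w$. If $i>0$, its linear part is $v$, so $v=0$. If $i=0$, we get $v\in\PP_n(F)$. The exactness of \eqref{eq:free} now gives $H^{>1}\Theta_n(F)=0$.

\smallskip
(ii) By (i) and Corollary~\ref{cor:simplex}, the map $T(R_\bullet)\to\LM_n(R_\bullet)$ is surjective and $\pi_1\LM_n(R_\bullet)=0$. Let $r(\xi)=0$, and write $\xi=\xi_0+\eta(0)-\eta(1)$ as in Proposition~\ref{prop:deform}. Since $r(\eta)=0$, the element $\delta\eta$ vanishes in $\Lambda^2\LM(F(t))$. By (ii) in lower weights, it vanishes in $\Lambda^2\Lf(F(t))$. So $\xi\in\RR_n(F)$.

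We now have surjections $\rho\colon\LM_m\to\Lf_m$ for $m\leq n$, compatible with the cobrackets.

\smallskip
(iii) The localization sequence gives
\begin{equation}\label{eq:loc}
H^i(F(t),\Q(m))\cong H^i(F,\Q(m))\oplus\bigoplus_{x}H^{i-1}(F(x),\Q(m-1)),
\end{equation}
where $x$ runs over the closed points of $\mathbb{A}^1_F$. By transfer, vanishing for $\overline F$ implies vanishing for each $F(x)$. So $F(t)$ satisfies vanishing in weights less than $n$, and $H^1(F(t),\Q(n))=H^1(F,\Q(n))$. By Lemma~\ref{lem:model}, every element of $\LM_n(F(t))$ with zero cobracket comes from $\LM_n(F)$.

Let $\eta\in\A_n(F(t))$ satisfy $\delta\eta=0$ in $\Lambda^2\Lf(F(t))$. By (iii) in lower weights, $r(\eta)$ has zero cobracket, so it is constant. By Proposition~\ref{prop:real}(ii), $r$ annihilates $\Sp_{t\to0}\eta-\Sp_{t\to1}\eta$. This proves the claim for $F$. An element of $\LM_n(F(t))$ annihilated by $\rho$ likewise has zero cobracket, and so is constant. It is then zero, because $\Lf(F)\to\Lf(F(t))$ is injective \cite[\S2.3]{CMRR}.

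\smallskip
(iv) Under the hypotheses of Theorem~\ref{thm:all} this follows from (iii) and \eqref{eq:depth}. For $n\leq3$ it follows from (i) and Lemma~\ref{lem:span}. For $n=4$, the case of weight two gives $\B_2(F)\cong\LM_2(F)$. By \eqref{eq:31}, the composition
\[
\Lambda^2\B_2(F)\lra\LM_4(F)/\D_4(F)\xrightarrow{\ \db\ }\Lambda^2\LM_2(F)
\]
is then bijective. The first map is surjective by Proposition~\ref{prop:four}, so the second is injective.

\smallskip
(v) Let $D_p$ and $Z_p$ be the image and the kernel of $H^1\Theta_n(R_p)\to\LM_n(R_p)$. By Corollary~\ref{cor:simplex} and (iv), $D_p$ is contained in the image of $T^{\rm cl}(R_p)$. The reverse inclusion also holds, since $\Li_n(x)$ and $\Li_n(1)$ define cocycles in $\Theta_n$ of $\mathbb{P}^1_\Q\setminus\{0,1,\infty\}$ and of $\Spec\Q$.

The space $Z_p$ is spanned by decomposable cocycles of degree one in $\Sym V_{\geq2}$. Under the hypotheses of Theorem~\ref{thm:all} there are none, by Lemma~\ref{lem:model}. (That lemma applies by Corollary~\ref{cor:simplex}, and because the motivic cohomology of $R_p$ embeds in that of its fraction field.) There are also none for $n\leq3$. For $n=4$, the space $Z_p$ is the image of $H^0\Theta_2(R_p)\otimes H^1\Theta_2(R_p)$, and $\pi_0H^1\Theta_2(R_\bullet)=0$. In all cases $\pi_0Z_\bullet=0$. Since $\pi_1H^1\Theta_n(R_\bullet)=0$ by Corollary~\ref{cor:simplex}, we get $\pi_1D_\bullet=0$. So Proposition~\ref{prop:deform} applies to $T^{\rm cl}$.

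By (v) in weight $n-1$, and trivially for $n=2$, we have the following.
\begin{itemize}
\item[$(*)$] If $\eta\in T^{\rm cl}(F(t))$ has zero cobracket in $\Lambda^2\Lf(F(t))$, then $\eta(0)=\eta(1)$ in $\B_n(F)$.
\end{itemize}
By (ii), this applies to the element $\eta$ of Proposition~\ref{prop:deform}. Hence every $\xi\in T^{\rm cl}(F)$ with $r(\xi)=0$ vanishes in $\B_n(F)$.

Finally, let $\xi\in T^{\rm cl}(F)$ vanish in $\Lf_n(F)$. Then $\xi=\Sp_{t\to0}\eta-\Sp_{t\to1}\eta$ in $\A_n(F)$, where $\delta\eta=0$ in $\Lambda^2\Lf(F(t))$. The truncated cobracket involves only weights at most $n-2$, in which $\rho$ is bijective for all fields. So $\db r(\eta)=0$, and by (iv) we have $r(\eta)=r(\eta')$ with $\eta'\in T^{\rm cl}(F(t))$. By (ii) and $(*)$, the element $\eta'(0)-\eta'(1)$ vanishes in $\B_n(F)$. Its difference with $\xi$ is annihilated by $r$, so it vanishes in $\B_n(F)$ too. Thus $\xi=0$ in $\B_n(F)$.
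\end{proof}

\subsection{The polylogarithmic complex}
\begin{proof}[Proof of Theorems~\ref{thm:four} and~\ref{thm:all}]
Parts (i)--(iii) of Theorem~\ref{thm:all} are contained in Proposition~\ref{prop:main}. Theorem~\ref{thm:four}(i) follows from parts (iv) and (v) of that proposition and from \eqref{eq:31}, since $\rho$ is surjective, and is bijective in weight two.

Let $E$ be one of the fields in Theorem~\ref{thm:four}(ii), or any field in the setting of Theorem~\ref{thm:all}. By Lemma~\ref{lem:model} and Proposition~\ref{prop:main}(i),(iii), we have $H^i(E,\Q(n))\cong H^i(\Lf(E),\Q)_n$ for $i\geq1$.

Following Goncharov, filter the weight $n$ part of the Chevalley--Eilenberg complex of $\Lf(E)$ by the number $b$ of factors of weight one. The graded pieces are $(\Lambda^\bullet\overline{\Lf}(E))_{n-b}\otimes\Lambda^bE^\times$. By \eqref{eq:free} and Proposition~\ref{prop:main}(iv),(v), their cohomology is $\B_{n-b}(E)\otimes\Lambda^bE^\times$ for $b\leq n-2$, zero for $b=n-1$, and $\Lambda^nE^\times$ for $b=n$. These are the terms of $\Gamma(E,n)$. So the natural map from $\Gamma(E,n)$ to the Chevalley--Eilenberg complex is a quasi-isomorphism.
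\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:number}]
By Borel's theorem, $\overline{\Q}$ satisfies vanishing in all weights. By \eqref{eq:loc}, so does $F(t)$. This gives \eqref{eq:conj} for $i\leq0$, and Theorem~\ref{thm:four}(ii) gives it for $i\geq1$. The space $H^1(F,\Q(4))=K_7(F)$ has dimension $r_2$, the number of complex places of $F$. By \cite[\S1.1]{GR}, there are $r_2$ elements of $H^1\Gamma(F,4)$ whose single-valued tetralogarithms at these places form an invertible matrix. These elements are therefore a basis, and the last claim follows.
\end{proof}

\begin{thebibliography}{EHKSY}
\bibitem[BMS]{BMS} A.~Beilinson, R.~MacPherson, V.~Schechtman, \emph{Notes on motivic cohomology}, Duke Math. J. 54 (1987).
\bibitem[BK]{BK} S.~Bloch, I.~K\v{r}\'{\i}\v{z}, \emph{Mixed Tate motives}, Ann. of Math. 140 (1994).
\bibitem[Bol]{Bol} V.~Bolbachan, \emph{On Goncharov's conjecture in next to Milnor degree}, preprint, 2024.
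\bibitem[Bor]{Bor} A.~Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).
\bibitem[CMRR]{CMRR} S.~Charlton, A.~Matveiakin, D.~Radchenko, D.~Rudenko, \emph{The Hopf algebra of formal multiple polylogarithms}, preprint, 2024.
\bibitem[CD]{CD} D.-C.~Cisinski, F.~D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.
\bibitem[Dan]{Dan} N.~Dan, \emph{Sur la conjecture de Zagier pour $n=4$. II}, preprint, 2011.
\bibitem[DG]{DG} P.~Deligne, A.~Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).
\bibitem[EHKSY]{EHKSY} E.~Elmanto, M.~Hoyois, A.~Khan, V.~Sosnilo, M.~Yakerson, \emph{Modules over algebraic cobordism}, Forum Math. Pi 8 (2020).
\bibitem[GKRW]{GKRW} S.~Galatius, A.~Kupers, O.~Randal-Williams, \emph{$E_\infty$-cells and general linear groups of infinite fields}, arXiv:2005.05620.
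\bibitem[Gan]{Gan} H.~Gangl, \emph{Multiple polylogarithms in weight 4}, arXiv:1609.05557.
\bibitem[Gon95]{Gon95} A.~Goncharov, \emph{Geometry of configurations, polylogarithms, and motivic cohomology}, Adv. Math. 114 (1995).
\bibitem[Gon19]{Gon19} A.~Goncharov, \emph{Hodge correlators}, J. Reine Angew. Math. 748 (2019).
\bibitem[GR]{GR} A.~Goncharov, D.~Rudenko, \emph{Motivic correlators, cluster varieties and Zagier's conjecture on $\zeta_F(4)$}, arXiv:1803.08585.
\bibitem[HZ]{HZ} R.~Hain, S.~Zucker, \emph{Unipotent variations of mixed Hodge structure}, Invent. Math. 88 (1987).
\bibitem[KRS1]{KRS1} A.~Kupers, D.~Rudenko, I.~Sierra, \emph{The Goncharov Lie coalgebra of a field}, arXiv:2606.23863.
\bibitem[KRS2]{KRS2} A.~Kupers, D.~Rudenko, I.~Sierra, \emph{Mixed Tate motives over number fields}, arXiv:2608.26392.
\bibitem[Lev08]{Lev08} M.~Levine, \emph{The homotopy coniveau tower}, J. Topol. 1 (2008).
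\bibitem[Lev10]{Lev10} M.~Levine, \emph{Tate motives and the fundamental group}, in: Cycles, motives and Shimura varieties, Tata Institute, 2010.
\bibitem[Mal]{Mal} N.~Malkin, \emph{Shuffle relations for Hodge and motivic correlators}, preprint, 2020.
\bibitem[Sus90]{Sus90} A.~Suslin, \emph{$K_3$ of a field, and the Bloch group}, Trudy Mat. Inst. Steklov. 183 (1990).
\bibitem[Sus03]{Sus03} A.~Suslin, \emph{On the Grayson spectral sequence}, Proc. Steklov Inst. Math. 241 (2003).
\bibitem[Tub]{Tub} S.~Tubach, \emph{On the Nori and Hodge realisations of Voevodsky motives}, Compos. Math. 161 (2025).
\end{thebibliography}
\end{document}
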